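# The thick subcategory, smash product and chromatic convergence theorems for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact Lie group $G$ and every prime $p$, we determine the Balmer spectrum of finite $p$-local genuine $G$-spectra and classify its thick tensor ideals. All inclusions between primes of finite height come from subquotients that are circles or cyclic $p$-groups. We then determine exactly which equivariant Johnson–Wilson localizations of finite height are smashing, and we prove equivariant chromatic convergence. The main new tool turns compact $E(n)$-local $G$-spectra into finite $G$-spectra, using the polynomial growth of Ravenel's spectra $X(k)$.

## 1. Introduction

Huang [Hu] computes the homotopy of the Borel $K(1)$-local $C_p$-sphere, which is one monochromatic piece of an equivariant sphere. Three structural questions lie behind such computations. Which monochromatic pieces are glued to which? Which chromatic localizations are smashing? Do these localizations recover the sphere? We answer all three for every compact Lie group.

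Everything is localized at a prime $p$, and all subgroups are closed. Put $K(0)=H\mathbb Q$ and $K(\infty)=H\mathbb F_p$. For $H\le G$ and $0\le n\le\infty$, let
$$P(H,n)=\{X \text{ a finite $G$-spectrum}: K(n)_*\Phi^HX=0\}.$$
Barthel, Greenlees and Hausmann [BGH] proved that these are all the prime ideals. They reduced the classification of thick tensor ideals to determining the inclusions between them.

### Previous results

The inclusions were known for:

- groups of square-free order [BS1], finite abelian groups [BHN], and a class of 2-groups containing the extraspecial groups [KL];
- all finite groups, by recent work of OpenAI [O] and of Burklund, Hausmann, Levy and Meier [BHLM];
- abelian compact Lie groups, and a general compact Lie group at primes that divide the order of none of its finite Weyl groups [BGH].

The last result excludes the primes at which the nonabelian structure matters, such as $p=2$ for $O(2)$ or $SU(2)$.

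The smash product theorem and chromatic convergence were known for finite abelian $p$-groups. See Behrens–Carlisle [BC], which builds on work of Balderrama [Ba], Carrick [C] and Hahn.

### New results

Throughout, $G$ is any compact Lie group. For $H\le J$, consider chains
$$H=H_0\lhd H_1\lhd\dots\lhd H_s=J$$
in which every quotient is a circle or a finite cyclic $p$-group. Let $\ell(H,J)$ be the least number of finite quotients in such a chain. Put $\ell(H,J)=\infty$ if there is no such chain.

Give the set $\operatorname{Sub}(G)$ of subgroups its compact Hausdorff-metric topology. Let $\mathcal S(H)$ be its smallest closed, conjugation-invariant subset that contains $H$ and is stable under passing from $H_0$ to $H_1$ whenever $H_0\lhd H_1$ with quotient a circle or a cyclic $p$-group.

**Theorem A (inclusions of primes).**

1. For $n<\infty$, we have $P(H,n)\subseteq P(J,m)$ if and only if $H$ lies in a conjugate $J'$ of $J$ with $m+\ell(H,J')\le n$.
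2. We have $P(H,\infty)\subseteq P(J,m)$ if and only if $J\in\mathcal S(H)$.

Part (1) is the main result. Part (2) belongs to classical Smith theory (compare [BGH]) and is included for completeness.

Call a function $f:\operatorname{Sub}(G)/G\to\mathbb N\cup\{\infty\}$ *allowed* if:

- **(U)** the set $\{f\ge n\}$ is closed for every $n$;
- **(T)** $f(H)\le f(J)$ whenever $H\lhd J$ and $J/H$ is a circle;
- **(C)** $f(H)\le f(J)+1$ whenever $H\lhd J$ and $J/H$ is a cyclic $p$-group.

The *type function* of a finite $G$-spectrum $X$ sends $H$ to the type of $\Phi^HX$. The type function of an ideal is the pointwise minimum over its objects.

**Theorem B (thick subcategory theorem).** Taking type functions is a bijection from thick tensor ideals of finite $G$-spectra to allowed functions. A function is the type function of a single finite $G$-spectrum if and only if it is locally constant and satisfies (T) and (C).

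For $h:\operatorname{Sub}(G)/G\to\{-1,0,1,\dots\}$, let $L_h$ be the Bousfield localization whose acyclics are the $X$ with $L_{h(H)}\Phi^HX=0$ for all $H$. Here $L_n$ is $E(n)$-localization and $L_{-1}=0$.

**Theorem C (smash product theorem).** The localization $L_h$ is smashing if and only if $h+1$ is allowed. In that case $\Phi^HL_hX\simeq L_{h(H)}\Phi^HX$ for all $X$ and $H$.

**Theorem D (chromatic convergence).** For every finite $G$-spectrum $X$, the map $X\to\lim_n (L_nS\otimes X)$ is an equivalence.

By (U) and compactness, every $h$ with $L_h$ smashing is bounded. So the limit in Theorem D is also the limit over all smashing $L_h$.

### Method

We first separate primes in the $E(n)$-local category, where complex orientations are available. This uses a Tate splitting argument of the kind introduced by Balmer and Sanders [BS1, BS2] and also used in [O]. It also uses the vanishing of the geometric fixed points of Borel $MU$ at nonabelian groups, as in [MNN, BHLM].

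The difficulty is to return from $E(n)$-local objects to finite spectra. Theorem 3.1 does this by a growth estimate, which to my knowledge is new. The estimate is followed by Jeff Smith's idempotents, applied as in Kuhn–Lloyd [KL].

We use neither [O] nor [BHLM], so we also obtain a short independent proof for finite groups. We do not address the periodicity theorem of [BHLM].

## 2. Background

We write $\otimes$ for the smash product, and "finite" means compact. Ordinary spectra are regarded as $G$-spectra by inflation. Put
$$k_i(Z)=\dim_{K(i)_*}K(i)_*Z,\qquad C_n=\operatorname{fib}(S\to L_nS).$$

**(F1) Chromatic facts** [R1, R2, HS]. Finite spectra of every type exist, and they are classified up to thick subcategory by type. A finite $K(n)$-acyclic spectrum is $E(n)$-acyclic. A ring spectrum that is $K(i)$-acyclic for all $0\le i\le\infty$ is zero.

For $n<\infty$, the functor $L_n$ is smashing and $L_nS$ lies in the thick tensor ideal generated by $MU$. The ring $MU[v_n^{-1}]$, with $v_0=p$, has the Bousfield class of $E(n)$ and is therefore $E(n)$-local. Finally,
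$$MU_*C_n\cong\Sigma^{-n-1}MU_*/(p^\infty,\dots,v_n^\infty).$$

**(F2) Equivariant facts** [LMS; BGH, §2]. The functors $\Phi^H$ are symmetric monoidal and jointly conservative. They preserve colimits, finiteness and connectivity.

For $H\lhd N$, the functor $\Phi^H:\mathrm{Sp}^N\to\mathrm{Sp}^{N/H}$ has a right adjoint $j_*$. We have $\Phi^{H'}j_*Z\simeq\Phi^{H'/H}Z$ if $H'\ge H$, and $\Phi^{H'}j_*Z=0$ otherwise.

Compact smooth $G$-manifolds are finite $G$-CW complexes [I], so restriction preserves finiteness. Hence coinduction preserves colimits and satisfies the projection formula.

**(F3) Results of [BGH, §1]**, with the height index shifted by one.

(a) Suppose $G$ is abelian. Then $P(H,n)\subseteq P(J,m)$ if and only if $H\le J$, the group $\pi_0(J/H)$ is a $p$-group, and $m+\operatorname{rk}\pi_0(J/H)\le n$.

(b) For any $G$, call $f$ *admissible* if $P(H,f(H)-1)\not\subseteq P(J,f(J))$ whenever $f(H)>0$ and $f(J)<\infty$. Type functions give a bijection from thick tensor ideals to admissible functions satisfying (U). The type functions of finite $G$-spectra are exactly the locally constant admissible functions.

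Applying (a) to the $J/H$-spectrum $\Phi^H\operatorname{res}_JX$ shows that all type functions satisfy (T) and (C).

**(F4) Thomason and Neeman** [T, N]. If $Z$ lies in the thick closure of a triangulated subcategory, then $Z\oplus\Sigma Z$ lies in that subcategory. If a compactly generated stable category is localized away from a set of compact objects, and $Z$ is compact in the localization, then $Z\oplus\Sigma Z$ is the image of a compact object.

**(F5) The prime 2** [W]. For $p=2$ and $0<i<\infty$, the symmetry of the smash product acts on $K(i)$-homology by
$$x\otimes y\mapsto y\otimes x+v_i\,\beta y\otimes\beta x.$$
Here $\beta$ is a $K(i)_*$-linear operation of odd degree with $\beta^2=0$.

## 3. From $E(n)$-local spectra to finite spectra

The $L_nS$-modules in $\mathrm{Sp}^G$ form a full subcategory, compactly generated by the objects $L_nS\otimes G/H_+$.

**Theorem 3.1.** Let $m\le n<\infty$. Suppose $Y$ is a compact $L_nS$-module in $\mathrm{Sp}^G$ with
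$$K(n)_*\Phi^HY=0,\qquad K(m)_*\Phi^JY\ne0 .$$
Then there is a finite $G$-spectrum with the same two properties.

### 3.1 Truncating modules

Ravenel's ring $X(k+1)$ is the Thom spectrum of $\Omega SU(k+1)\to\Omega SU\simeq BU$. These spectra form a sequence of $\mathbb E_2$-rings with colimit $MU$.

Fix $k\ge1$ and put $A=X(k+1)$. Then $H_*A=\mathbb Z_{(p)}[b_1,\dots,b_k]$ with $|b_j|=2j$, and this is the evident subring of $H_*MU$ [R1, §3]. Give $A$ a minimal cell structure. Let $A_d$ be its $d$-skeleton and let $\lambda(d)$ be the number of cells of $A_d$. Counting monomials gives $c>0$ such that, as $d\to\infty$,
$$\lambda(d)\ge cd^k,\qquad \lambda(d)-\lambda(d-1)=O(d^{k-1}).\tag{1}$$

For $i<\infty$, put $\Lambda=K(i)_*A$. The Atiyah–Hirzebruch spectral sequence collapses by evenness, so $\Lambda=K(i)_*[b_1,\dots,b_k]$. This ring is commutative also at $p=2$, by (F5) and evenness. Likewise $K(i)_*MU$ is polynomial over $\Lambda$.

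The *rank* of a graded module over a graded domain is its dimension after inverting all nonzero homogeneous elements. A *finite cell $A$-module* is an $A$-module in $\mathrm{Sp}^G$ obtained from modules $A\otimes G/H_+$ by finitely many shifts and cofibers. We use the same term for $MU$.

**Lemma 3.2.** For a finite cell $A$-module $M$, there are maps of $G$-spectra $M_d\to M$, for $d\in\mathbb Z$, such that:

1. $M_d$ is built from finitely many cells $\Sigma^jG/H_+$ with $j\le d$;
2. the cofiber $M/M_d$ is $(d+1)$-connective;
3. for each $H$, each constant $a$, and $\mathbb F=\mathbb Q$ or $\mathbb F_p$,
$$\sum_{s>d-a}\dim H_s(\Phi^HM_d;\mathbb F)=O(d^{k-1}).$$

No compatibility between different values of $d$ is asserted.

*Proof.* For $M=A\otimes G/J_+$, take $M_d=A_d\otimes G/J_+$. The first two properties are clear. Since $(G/J)^H$ is a compact manifold, only cells of $A_d$ of dimension greater than $d-a-\dim G$ contribute to the sum. So the third property follows from (1).

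For shifts, take $(\Sigma^jM)_d=\Sigma^jM_{d-j}$.

Now let $M$ be the cofiber of a map $U\to V$, where the lemma holds for $U$ and $V$. The composite $U_{d-1}\to V\to V/V_d$ is null, by the first two properties. Choose a lift $U_{d-1}\to V_d$ and let $M_d$ be its cofiber. We obtain a map $M_d\to M$ and cofiber sequences
$$V_d\to M_d\to\Sigma U_{d-1},\qquad V/V_d\to M/M_d\to\Sigma(U/U_{d-1}).$$
These give all three properties. ∎

**Lemma 3.3 (growth).** In this situation, fix $H$ and $i<\infty$, and put $V=K(i)_*\Phi^HM$.

1. If $V$ has rank zero over $\Lambda$, then $k_i(\Phi^HM_d)=O(d^{k-1})$.
2. If $V$ has positive rank, then $k_i(\Phi^HM_d)\ge c'd^k$ for some $c'>0$ and all large $d$.

*Proof.* Write $Z=\Phi^HM$ and $Z_d=\Phi^HM_d$. Let $\mathbb F=\mathbb Q$ if $i=0$, and $\mathbb F=\mathbb F_p$ otherwise. Then $Z$ is a compact $A$-module. So it is bounded below, and $H_*(Z;\mathbb F)$ is finitely generated over the Noetherian ring $H_*(A;\mathbb F)$.

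Let $F_s$ denote the skeletal filtrations of $\Lambda$ and $V$. Then $F_s\Lambda\cdot F_tV\subseteq F_{s+t}V$. The filtration terms are $K(i)_*$-modules, and $\dim F_s\Lambda=\lambda(s)$.

*Positive rank.* The cofiber of $Z_d\to Z$ is $(d+1)$-connective, so the $d$-skeleton of $Z$ lifts to $Z_d$. Hence the image of $K(i)_*Z_d$ contains $F_dV$. Choose a homogeneous element $x\in F_eV$ with zero annihilator. Then
$$k_i(Z_d)\ge\dim(F_{d-e}\Lambda\cdot x)=\lambda(d-e),$$
and (1) gives the claim.

*Rank zero.* Consider the Atiyah–Hirzebruch spectral sequence
$$E^2_s(Z)=H_s(Z;\mathbb F)\otimes K(i)_*\Longrightarrow V.$$
It is a module over the collapsing spectral sequence for $A$. Its $E^2$-page is therefore a Noetherian module over $\operatorname{gr}\Lambda$, and the boundaries form an ascending chain of submodules. This chain stabilizes. So $E^r(Z)=E^\infty(Z)$ for some finite $r$, and $E^\infty(Z)=\operatorname{gr}V$ is finitely generated.

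Lift bihomogeneous generators of $\operatorname{gr}V$ to homogeneous elements $x_j\in F_{s_j}V$. The filtration is bounded below, so
$$F_dV=\sum_jF_{d-s_j}\Lambda\cdot x_j.$$
Since the rank is zero, some nonzero homogeneous $y\in F_e\Lambda$ annihilates every $x_j$. Multiplication by $y$ is injective on $\Lambda$. Thus
$$\dim F_dV\le\sum_j\bigl(\lambda(d-s_j)-\lambda(d-s_j-e)\bigr)=O(d^{k-1}).\tag{2}$$

The map $E^2_s(Z_d)\to E^2_s(Z)$ is an isomorphism for $s\le d-1$. An isomorphism on $E^q_s$ for $s\le t$ gives an isomorphism on $E^{q+1}_s$ for $s\le t-q$. Hence $E^r_s(Z_d)\cong E^\infty_s(Z)$ for $s\le d-r^2$. It follows that
$$k_i(Z_d)\le\sum_s\dim E^r_s(Z_d)\le\dim F_dV+\sum_{s>d-r^2}\dim H_s(Z_d;\mathbb F).$$
The integer $r$ does not depend on $d$. Both terms are therefore $O(d^{k-1})$, by (2) and Lemma 3.2. ∎

### 3.2 Smith's idempotents

The next lemma is due to Jeff Smith; see [R2, Appendix C] and [KL]. We recall the proof.

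**Lemma 3.4.** For each $t\ge1$ there are an integer $r$ and an idempotent $e\in\mathbb Z_{(p)}[\Sigma_r]$ such that, for every finite spectrum $Z$ and every $i<\infty$:

- if $k_i(Z)<t$, then $k_i(eZ^{\otimes r})=0$;
- if $k_i(Z)\ge(p-1)t$, then $k_i(eZ^{\otimes r})>0$.

*Proof.* Let $\mu$ be the partition with rows $(p-1)t,(p-1)(t-1),\dots,p-1$, and let $r=|\mu|$. The box in row $u$ and column $(p-1)w-c$, where $0\le c\le p-2$, has hook length $p(t+1-u-w)+c+1$. This is prime to $p$. So the Young symmetrizer divided by the product of the hook lengths is an idempotent $e\in\mathbb Z_{(p)}[\Sigma_r]$.

Let $V$ be a free $\mathbb Z_{(p)}$-supermodule of rank $(a|b)$. Then $eV^{\otimes r}$ is free, and its rationalization is the Schur functor $S_\mu(V_{\mathbb Q})$. By [D, Corollary 1.9], this vanishes exactly when $\mu$ contains the box $(a+1,b+1)$, that is, when $(p-1)(t-a)>b$. The inequality holds if $a+b<t$. It fails if $a+b\ge(p-1)t$.

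Base change to $K(i)_*$ proves the lemma when $p$ is odd or $i=0$.

In the remaining case, filter $V=K(i)_*Z$ by $\beta V\subseteq V$. By (F5), the induced filtration of $V^{\otimes r}$ is $\Sigma_r$-invariant, and the action on its associated graded is the ordinary permutation action. Applying $e$ is exact, so the same conclusion holds. ∎

### 3.3 Proof of Theorem 3.1

*Step 1: pass to $MU$.* Put $R=MU[v_n^{-1}]$. Since $R\otimes L_nS\simeq R$, the $MU$-module $R\otimes Y$ lies in the thick subcategory generated by the modules $R\otimes G/H'_+$.

The modules $M[v_n^{-1}]$, with $M$ a finite cell $MU$-module, form a triangulated subcategory. Indeed, by compactness every map between two of them has the form $v_n^{-j}f$, with $f$ defined before localization. By (F4) there is a finite cell $MU$-module $\widetilde M$ with
$$\widetilde M[v_n^{-1}]\simeq R\otimes(Y\oplus\Sigma Y).$$

For $i\le n$ we have $K(i)_*R\ne0$, so the Hurewicz image of $v_n$ in the domain $K(i)_*MU$ is nonzero. Inverting it does not change ranks. Hence, for every subgroup $H'$,
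$$\operatorname{rank}_{K(i)_*MU}K(i)_*\Phi^{H'}\widetilde M=2k_i(\Phi^{H'}Y).\tag{3}$$

*Step 2: descend to $X(k+1)$.* By compactness and $MU=\operatorname{colim}X(k)$, a map between the base changes to $MU$ of two finite cell $X(k)$-modules is defined over some $X(k')$. Induction on the construction of $\widetilde M$ gives
$$\widetilde M\simeq MU\otimes_AM$$
for some $A=X(k+1)$ with $k\ge1$ and some finite cell $A$-module $M$.

Since $K(i)_*MU$ is free over $\Lambda=K(i)_*A$, we have
$$K(i)_*\Phi^{H'}\widetilde M\cong K(i)_*MU\otimes_\Lambda K(i)_*\Phi^{H'}M.$$
Extension of domains preserves rank. By (3), $K(n)_*\Phi^HM$ has rank zero and $K(m)_*\Phi^JM$ has positive rank.

*Step 3: truncate.* By Lemma 3.3, for large $d$ the finite $G$-spectrum $M_d$ satisfies
$$k_m(\Phi^JM_d)\ge(p-1)\bigl(k_n(\Phi^HM_d)+1\bigr).$$
Apply Lemma 3.4 with $t=k_n(\Phi^HM_d)+1$, and put $X=e(M_d)^{\otimes r}$. This is a finite $G$-spectrum. Geometric fixed points are symmetric monoidal, so $\Phi^{H'}X\simeq e(\Phi^{H'}M_d)^{\otimes r}$. Therefore $K(n)_*\Phi^HX=0$ and $K(m)_*\Phi^JX\ne0$. ∎

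## 4. Borel spheres and normalizers

In this section we allow $n=\infty$, with the convention $L_\infty S=S$. For a compact Lie group $Q$ and a spectrum $E$, put
$$b_Q(E)=F(EQ_+,E),\qquad \tau_n(Q)=\Phi^Qb_Q(L_nS).$$
Recall that a group is *$p$-toral* if its identity component is a torus and its component group is a $p$-group.

**Lemma 4.1.** Suppose $K(i)_*\tau_n(Q)\ne0$.

1. If $n<\infty$, then $Q$ is abelian, $\pi_0Q$ is a $p$-group, and $i+\operatorname{rk}\pi_0Q\le n$.
2. If $n=\infty$, then $Q$ is $p$-toral.

*Proof.* (1) Suppose $Q$ is nonabelian. It has an irreducible complex representation $V$ of dimension at least two, so $\mathbb P(V)^Q=\emptyset$. By the projective bundle theorem, $b_Q(MU)$ is a retract of $D(\mathbb P(V)_+)\otimes b_Q(MU)$. Hence $\Phi^Qb_Q(MU)=0$.

It follows that $\Phi^Qb_Q(MU\otimes Z)=0$ for every spectrum $Z$, since this is a module over the zero ring. By (F1), $L_nS$ lies in the thick subcategory generated by the spectra $MU\otimes Z$. So $\tau_n(Q)=0$, a contradiction.

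Thus $Q$ is abelian. Let $X$ be a finite $Q$-spectrum whose underlying spectrum is $K(n)$-acyclic. Then
$$X\otimes b_Q(L_nS)\simeq F(EQ_+,X\otimes L_nS)=0.$$
Applying $K(i)_*\Phi^Q$ gives $K(i)_*\Phi^QX=0$. So $P(1,n)\subseteq P(Q,i)$ in finite $Q$-spectra, and (F3a) gives the remaining claims.

(2) Let $T$ be a maximal torus of $Q$. Let $Q'$ be the preimage in $N_QT$ of a Sylow $p$-subgroup of $N_QT/T$. Then $Q'$ is $p$-toral and $\chi(Q/Q')$ is prime to $p$.

The composite $S\to Q/Q'_+\to S$ of transfer and projection has underlying degree $\chi(Q/Q')$. It therefore becomes an equivalence after tensoring with the Borel-complete spectrum $b_Q(S)$. So $b_Q(S)$ is a retract of $Q/Q'_+\otimes b_Q(S)$, and $\tau_\infty(Q)=0$ unless $Q'=Q$. ∎

**Proposition 4.2.** Suppose that $P(H,n)\subseteq P(J,m)$ and that $J$ is not conjugate to $H$. Then there are a subgroup $H\lneq H'\le N_GH$ and a height $i$ such that
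$$K(i)_*\tau_n(H'/H)\ne0\quad\text{and}\quad P(H',i)\subseteq P(J,m).$$

*Proof.* We have $m\le n$: for finite $n$, test the inclusion on a type $n+1$ spectrum with trivial action.

Put $R=L_nS$, $N=N_GH$ and $W=N/H$. Let $\mathcal F$ be the family of subgroups that contain no conjugate of $H$. Let $\mathcal F'$ be the family obtained by adjoining the conjugates of $H$.

If $J\in\mathcal F$, then $G/J_+$ lies in $P(H,n)$ but not in $P(J,m)$. So $J\notin\mathcal F'$.

Assume that the conclusion fails. We will construct a finite $G$-spectrum in $P(H,n)\setminus P(J,m)$.

*Step 1: a completion of $R$ at $H$.* Consider the symmetric monoidal functor
$$\phi:\mathrm{Sp}^G\to\mathrm{Sp}^N\xrightarrow{\Phi^H}\mathrm{Sp}^W\to\operatorname{Fun}(BW,\mathrm{Sp}).$$
Its right adjoint sends $R$, with trivial action, to the ring
$$B=\operatorname{Coind}_N^G\,j_*b_W(R).$$
Let $u:R\to B$ be the unit of the adjunction. For every subgroup $H'$, adjunction gives
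$$B^{H'}\simeq\operatorname{map}_{BW}\bigl(\Sigma^\infty_+(G/H')^H,R\bigr).$$
This vanishes for $H'\in\mathcal F$. Hence $B\simeq\widetilde E\mathcal F\otimes B$ and $\Phi^HB\simeq B^H$.

For $H'=H$ we have $(G/H)^H=W$. The formula identifies the map $R\to B^H$ with the equivalence $R\to F(EW_+,R)$ of ordinary spectra. So $\Phi^Hu$ is an equivalence.

*Step 2: remove the larger subgroups.* Consider the ring $N$-spectrum
$$\Theta=\operatorname{res}_N\widetilde E\mathcal F'\otimes j_*b_W(R).$$
By (F2), $\Phi^{H'}\Theta$ is $\tau_n(H'/H)$ if $H'\gneq H$, and is zero otherwise.

By our assumption, whenever $K(i)_*\Phi^{H'}\Theta\ne0$ there is a finite $G$-spectrum in $P(H',i)\setminus P(J,m)$. There are countably many conjugacy classes of pairs $(H',i)$. Choose one such spectrum for each relevant class, and list them as $X_1,X_2,\dots$, padding with copies of $S$ if necessary.

Form the associative ring
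$$T=\operatorname*{colim}_s\ \operatorname{End}(X_1)\otimes\dots\otimes\operatorname{End}(X_s)$$
along the unit maps, where $\operatorname{End}(X)=DX\otimes X$. Then $K(i)_*\Phi^{H'}(\operatorname{res}_NT\otimes\Theta)=0$ for all $H'\le N$ and all $0\le i\le\infty$. By (F1) and (F2), $\operatorname{res}_NT\otimes\Theta=0$.

The sphere is compact, so the unit of this ring is already null at some finite stage $s$. Put $X=X_1\otimes\dots\otimes X_s$. The ring $\operatorname{res}_N\operatorname{End}(X)\otimes\Theta$ is zero, and so is its module $\operatorname{res}_NX\otimes\Theta$. The projection formula gives
$$\widetilde E\mathcal F'\otimes B\otimes X=0.\tag{4}$$
Moreover $X\notin P(J,m)$, because this ideal is prime.

*Step 3: split off $H$.* Put $Z=\widetilde E\mathcal F\otimes R\otimes X$ and consider
$$E\mathcal F'_+\otimes Z\longrightarrow Z\xrightarrow{\ u\ }B\otimes X.$$
By Step 1 and (4), both ends have nonzero geometric fixed points only at conjugates of $H$. At those subgroups both maps are equivalences. So the composite is an equivalence. Hence the cofiber $Z'=\widetilde E\mathcal F'\otimes Z$ of the first map is a retract of $Z$.

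The category of $\widetilde E\mathcal F\otimes R$-modules is the localization of $R$-modules away from the compact objects $R\otimes G/H'_+$ with $H'\in\mathcal F$. In this category $Z$ is compact, and hence so is $Z'$. By (F4) there is a compact $R$-module $Y$ with
$$\widetilde E\mathcal F\otimes Y\simeq Z'\oplus\Sigma Z'.$$
Then $\Phi^HY=0$. Since $J\notin\mathcal F'$, the spectrum $R\otimes\Phi^JX$ is a summand of $\Phi^JY$. As $m\le n$, this gives $K(m)_*\Phi^JY\ne0$.

If $n=\infty$, then $Y$ is itself a finite $G$-spectrum in $P(H,n)\setminus P(J,m)$. If $n<\infty$, Theorem 3.1 supplies one. Either way we have a contradiction. ∎

## 5. The Balmer spectrum

**Proof of Theorem A(1).** If a suitable chain exists, apply (T) and (C) along it. Every type function then satisfies $f(H)\le f(J)+n-m$. So $f(H)>n$ implies $f(J)>m$, which is the required inclusion.

Conversely, suppose $P(H,n)\subseteq P(J,m)$. As before, $m\le n$. We use induction on $n+\dim G-\dim H$. If $J$ is conjugate to $H$, we are done.

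Otherwise, Proposition 4.2 and Lemma 4.1 give $H\lhd H'$ and $i$ with $P(H',i)\subseteq P(J,m)$. Here $H'/H$ is nontrivial, and is the product of a torus and an abelian $p$-group of some rank $r\le n-i$. In particular, $\ell(H,H')\le r$.

If $r>0$ then $i<n$, and if $r=0$ then $\dim H'>\dim H$. So the induction hypothesis applies to $(H',i)$. It gives a conjugate $J'\ge H'$ of $J$ with $m+\ell(H',J')\le i$. Concatenating chains gives
$$m+\ell(H,J')\le i+r\le n.\qquad∎$$

**Proof of Theorem A(2).** For $X\in P(H,\infty)$, the type function of $X$ is allowed and is infinite at $H$. It is therefore infinite on $\mathcal S(H)$. This proves sufficiency.

For necessity, consider
$$\mathcal Z=\{H'\in\mathcal S(H):P(H',\infty)\subseteq P(J,m)\}.$$
This set contains $H$. It is the intersection of $\mathcal S(H)$ with the sets $\{H':\Phi^{H'}X\ne0\}$ for $X\notin P(J,m)$. It is closed because type functions of finite spectra are locally constant.

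A chain of subgroups converges in $\operatorname{Sub}(G)$ to the closure of its union. By Zorn's lemma, $\mathcal Z$ has a maximal element $H_0$.

Suppose $H_0$ is not conjugate to $J$. Proposition 4.2 and Lemma 4.1 give $H_0\lhd H_1$, with nontrivial $p$-toral quotient, such that $P(H_1,\infty)\subseteq P(J,m)$. A $p$-toral group has a subnormal series with quotients circles and cyclic $p$-groups. So $H_1\in\mathcal Z$, contradicting maximality. Hence $J$ is conjugate to $H_0$ and lies in $\mathcal S(H)$. ∎

**Proof of Theorem B.** By (F3), it remains to show that an allowed function $f$ is admissible. Suppose that $P(H,f(H)-1)\subseteq P(J,f(J))$, with $f(H)>0$ and $f(J)<\infty$.

If $f(H)<\infty$, Theorem A(1) gives a conjugate $J'\ge H$ of $J$ with $f(J)+\ell(H,J')\le f(H)-1$. But (T) and (C) give $f(H)\le f(J)+\ell(H,J')$, a contradiction.

If $f(H)=\infty$, then $f$ is infinite on $\mathcal S(H)$. This set contains $J$ by Theorem A(2), again a contradiction. ∎

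### Consequences for group actions

**Corollary 5.1 (sharp chromatic Floyd inequality).** Let $H\le G$ and $m,n<\infty$. The inequality
$$\dim K(m)_*(X^G)\le\dim K(n)_*(X^H)$$
holds for all finite $G$-CW complexes $X$ if and only if $n\ge m+\ell(H,G)$.

*Proof.* We follow the method of [KL]. If the inequality fails for $X$, apply Lemma 3.4 to a high tensor power of $\Sigma^\infty_+X$. This produces an object of $P(H,n)\setminus P(G,m)$. (If the right side is zero, use $\Sigma^\infty_+X$ itself.)

Conversely, let $Y\in P(H,n)\setminus P(G,m)$. By (F4), a suspension of $Y\oplus\Sigma Y$ by a representation is the $p$-local suspension spectrum of a finite based $G$-CW complex. That complex violates the inequality. Now apply Theorem A. ∎

For $p$-toral groups, the existence of any such inequality is decided by the Lie algebras $\mathfrak h\subseteq\mathfrak g$.

**Corollary 5.2.** If $G$ is $p$-toral, then $\ell(H,G)<\infty$ if and only if $H$ acts trivially on $\mathfrak g/\mathfrak h$.

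*Proof.* A subnormal chain from $H$ to $G$ filters $\mathfrak g/\mathfrak h$ with trivial $H$-representations as quotients. Since $H$ is compact, the whole action is then trivial.

Conversely, $N_GH/H=(G/H)^H$ has tangent space $(\mathfrak g/\mathfrak h)^H$. If the action is trivial, the identity component $G_0$ therefore normalizes $H$. The quotient $HG_0/H$ is a torus, and $HG_0/G_0$ is subnormal in the finite $p$-group $\pi_0G$. ∎

**Example 5.3 (infinite blueshift).** Let $p=2$ and $G=O(2)$. Write $D_{2^j}$ for the dihedral subgroup of order $2^j$, so that $D_2$ is generated by a reflection. The normalizer of $D_{2^j}$ is $D_{2^{j+1}}$, and these groups converge to $O(2)$. Hence $\Phi^{D_2}X=0$ forces $\Phi^{O(2)}X=0$ for finite $X$.

Now fix $n$. Put $f(D_{2^j})=\max(n+1-j,0)$ for $j\ge1$, and put $f=0$ on all other conjugacy classes. This function is locally constant and allowed. So there is a finite $O(2)$-spectrum $X$ such that $\Phi^{D_2}X$ has type $n$ and $\Phi^{O(2)}X$ has type $0$.

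Thus Smith's theorem holds for this pair with mod 2 coefficients, but it has no analogue at any finite height. This cannot happen for finite groups.

## 6. The smash product theorem

For $H\le G$, let $E\langle H\rangle=E\mathcal F'_+\otimes\widetilde E\mathcal F$, with the families of Proposition 4.2. Its geometric fixed points are $S$ at conjugates of $H$ and zero elsewhere. So $L_h$ is Bousfield localization at $\bigoplus_{(H)}E\langle H\rangle\otimes L_{h(H)}S$.

We will use the fact that an idempotent algebra is determined by its Bousfield class.

**Proof of Theorem C.** Suppose $h+1$ is allowed. By Theorem B it is the type function of an ideal $\mathcal I$. Let $S\to U$ be the finite localization away from $\mathcal I$.

The fiber of $S\to\Phi^HU$ lies in the localizing subcategory generated by finite spectra of type greater than $h(H)$. Also, $\Phi^HU$ annihilates a finite spectrum of type exactly $h(H)+1$. So $\Phi^HU$ is the finite localization $L^f_{h(H)}S$.

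Choose $N\ge0$ bounding $h$. The algebra $U\otimes L_NS$ is idempotent, and comparison of Bousfield classes gives
$$\Phi^H(U\otimes L_NS)\simeq L^f_{h(H)}S\otimes L_NS\simeq L_{h(H)}S.$$
Tensoring with this algebra is thus a localization with the same acyclics as $L_h$. So $L_h$ is smashing and has the stated geometric fixed points.

Conversely, suppose $L_h$ is smashing, and now put $U=L_hS$. Testing on $E\langle H\rangle\otimes Z$, for ordinary spectra $Z$, shows that the idempotent algebra $\Phi^HU$ has the Bousfield class of $L_{h(H)}S$. So $\Phi^HU\simeq L_{h(H)}S$.

*Condition (U).* Suppose $h(H)<n$, and let $F$ be a finite spectrum of type $n$. The ring $U_F=U\otimes\operatorname{End}(F)$ has $\Phi^HU_F=0$. Equivalently,
$$\operatorname*{colim}_{V^H=0}\ S^V\otimes\operatorname{res}_HU_F=0,$$
where $V$ runs over representations of $H$. By compactness, the product $S\to S^V\otimes\operatorname{res}_HU_F$ of the Euler class and the unit is null for some such $V$. For every $H'\le H$ with $V^{H'}=0$, it follows that $\Phi^{H'}U_F=0$, that is, $h(H')<n$.

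Let $H_j\to H$ in $\operatorname{Sub}(G)$. By Montgomery–Zippin [MZ], after conjugating by elements tending to $1$ we may assume that $H_j\le H$ for large $j$. Then $V^{H_j}=0$ for large $j$, since otherwise fixed unit vectors would accumulate at an $H$-fixed unit vector. So $\{h<n\}$ is open.

*Conditions (T) and (C).* We first show that
$$K(n)_*\tau_n(S^1)\ne0\quad(n\ge0),\qquad K(n-1)_*\tau_n(C_{p^a})\ne0\quad(n,a\ge1).\tag{5}$$
Apply Proposition 4.2 to the inclusion $P(1,n)\subseteq P(S^1,n)$. By Lemma 4.1 and (F3a), the resulting pair $(H',i)$ satisfies $n\le i\le n-\operatorname{rk}\pi_0H'$, with $\pi_0H'$ a $p$-group. As $H'\ne1$, this forces $(H',i)=(S^1,n)$.

For the inclusion $P(1,n)\subseteq P(C_{p^a},n-1)$ we similarly get $n-1+\operatorname{rk}(C_{p^a}/H')\le i\le n-1$. So $(H',i)=(C_{p^a},n-1)$. This proves (5).

Now let $H\lhd J$, put $Q=J/H$, and suppose $n=h(H)\ge0$. The $Q$-spectrum $U'=\Phi^H\operatorname{res}_JU$ has underlying algebra $L_nS$. Hence there is a ring map
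$$U'\to F(EQ_+,U'\otimes L_nS)\simeq b_Q(L_nS).$$
Applying $\Phi^Q$ gives a ring map $L_{h(J)}S\to\tau_n(Q)$. By (5), $h(J)\ge n$ if $Q$ is a circle, and $h(J)\ge n-1$ if $Q$ is a nontrivial cyclic $p$-group and $n\ge1$. The remaining cases of (T) and (C) hold trivially. ∎

## 7. Chromatic convergence

Carrick reduced the finite abelian case to classifying spaces by the tom Dieck splitting; see [BC]. For a Lie group that splitting has infinitely many summands, so we need a rate of convergence that is uniform over them.

Say that a spectrum $M$ has *exponent at most $t$* if the map
$$\pi_*(C_{n+t}\otimes M)\to\pi_*(C_n\otimes M)$$
is zero for all $n\ge0$. This condition is preserved by shifts, retracts and arbitrary sums. Exponents are subadditive in cofiber sequences. By (F1), $MU_*C_{n+1}$ and $MU_*C_n$ lie in degrees of opposite parity, so $MU$ has exponent at most $1$.

The next lemma is the argument of Hopkins and Ravenel [R2, Chapter 8]; compare Barthel [Bar].

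**Lemma 7.1.** If $Z$ is connective and $MU\otimes Z$ has finite exponent, then $\lim_n(C_n\otimes Z)=0$.

*Proof.* Let $t$ bound the exponent, and let $I=\operatorname{fib}(S\to MU)$. Then $I$ is $1$-connective, and each $MU\otimes I^{\otimes s}$ is a sum of shifts of $MU$. So $MU\otimes I^{\otimes s}\otimes Z$ has exponent at most $t$.

Consequently, a class in $\pi_j(I^{\otimes s}\otimes C_{n+t}\otimes Z)$ has zero $MU$-Hurewicz image after mapping to level $n$. It then lifts to $\pi_j(I^{\otimes(s+1)}\otimes C_n\otimes Z)$. By induction, the image of $\pi_j(C_{n+st}\otimes Z)$ in $\pi_j(C_n\otimes Z)$ lies in the image of
$$\pi_j(I^{\otimes s}\otimes C_n\otimes Z)\to\pi_j(C_n\otimes Z).\tag{6}$$

Fix $j$ and $n$. Since $L_nS$ lies in the thick ideal generated by $MU$, the map $I^{\otimes s}\otimes L_nS\to L_nS$ is null for large $s$. Take such an $s$ with $s>j$.

Then $\pi_j(I^{\otimes s}\otimes Z)=0$, so every class in the source of (6) comes from $\pi_{j+1}(I^{\otimes s}\otimes L_nS\otimes Z)$. That group maps to zero in $\pi_{j+1}(L_nS\otimes Z)$. Thus (6) is zero.

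Each tower $\{\pi_j(C_n\otimes Z)\}_n$ is therefore pro-zero, and the Milnor sequence gives the result. ∎

**Lemma 7.2.** For every subgroup $Q\le U(d)$, the spectrum $MU\otimes BQ_+$ has exponent at most $(d^2+1)2^d$.

*Proof.* Let $T\le U(d)$ be the diagonal torus. First suppose $Q\le T$. Then $T/Q$ is a torus of dimension $e\le d$. As a $T$-space it is a product $\prod_{j=1}^eS(\chi_j)$ of unit circles of characters.

The cofiber sequences $S(\chi_j)_+\to S^0\to S^{\chi_j}$ build $T/Q_+$ stably from $2^e$ shifts of complex representation spheres $S^V$. By the Thom isomorphism, each $MU\otimes(S^V)_{hT}$ is a sum of shifts of $MU$. So $MU\otimes BQ_+$ has exponent at most $2^d$.

For general $Q$, the flag bundle theorem makes $MU\otimes BQ_+$ a retract of
$$MU\otimes\bigl((U(d)/T)_{hQ}\bigr)_+\simeq MU\otimes\bigl((Q\backslash U(d))_{hT}\bigr)_+ .$$
The compact $T$-manifold $Q\backslash U(d)$ has dimension at most $d^2$. Its equivariant skeleta filter the right side in at most $d^2+1$ layers. Each layer is a sum of shifts of spectra $MU\otimes BQ'_+$ with $Q'\le T$, and so has exponent at most $2^d$. ∎

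**Lemma 7.3.** There is an integer $d$ such that every Weyl group $W_H=N_GH/H$ embeds in $U(d)$.

*Proof.* By tom Dieck's finiteness theorem [tD, Theorem 1], the orders $|\pi_0W_H|$ are bounded independently of $H$. There are only finitely many compact connected Lie groups of dimension at most $\dim G$, up to isomorphism. Choose a faithful representation of each. Inducing from the identity component of $W_H$ gives a faithful representation of $W_H$ of bounded dimension. ∎

**Proof of Theorem D.** We must show that $\lim_n(C_n\otimes X)=0$. Categorical fixed points preserve limits, and $(C_n\otimes X)^H\simeq C_n\otimes X^H$. Restriction preserves finiteness. So it suffices to prove $\lim_n(C_n\otimes X^G)=0$ for every compact Lie group $G$ and every finite $X$.

This condition is thick in $X$, so we may take $X=G/J_+$. The tom Dieck splitting [LMS, V.11.1] gives
$$X^G\simeq\bigoplus_{(H)}\Sigma^\infty\bigl(S^{\operatorname{Ad}W_H}\wedge(G/J)^H_+\bigr)_{hW_H},$$
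where $\operatorname{Ad}$ denotes the adjoint representation. In particular $X^G$ is connective.

The based $W_H$-space $S^{\operatorname{Ad}W_H}\wedge(G/J)^H_+$ has an equivariant cell structure with cells of dimension at most $2\dim G$. So its homotopy orbits have a filtration with at most $2\dim G+1$ layers. Each layer is a sum of shifts of spectra $BQ_+$ with $Q\le W_H$.

Choose $d$ as in Lemma 7.3. By Lemma 7.2, after tensoring with $MU$ every summand has exponent at most
$$(2\dim G+1)(d^2+1)2^d.$$
This bound does not depend on $H$, so it also holds for $MU\otimes X^G$. Lemma 7.1 completes the proof. ∎
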